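# Bernstein–Sato Polynomials of Secant Varieties of Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cone swept out by the spans of $m-1$ points on a smooth projective curve embedded by a line bundle of large degree. If this cone has codimension $c\ge 2$, the Bernstein–Sato polynomial of its ideal is shown to be
$$\prod_{j=1}^{m}\prod_{d=0}^{j-1}\Big(s+2+\frac{c-2+d}{j}\Big),$$
whatever the genus. All local Bernstein–Sato polynomials are determined as well, and the strong monodromy conjecture is proved with multiplicities. The results cover all non-principal ideals of minors of generic Hankel matrices and all hyperelliptic Brill–Noether loci other than the theta divisor. They rest on a description of the blow-up of the ideal by Bézout identities, on which the Euclidean algorithm provides product coordinates.

## 1 Introduction

Let $C$ be a smooth connected complex projective curve of genus $g$, let $L$ be a line bundle on $C$, and put $X=H^0(L)^*$ and $n=\dim X$. An effective divisor $G$ spans the subspace $\langle G\rangle=H^0(L-G)^\perp$ of $X$, and
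$$\sigma_r=\bigcup_{\deg G=r}\langle G\rangle$$
is the affine cone over a secant variety of $C$. The *rank* of $x\in X$ is the least $r$ with $x\in\sigma_r$. For $C=\mathbb P^1$ the ideal of $\sigma_{m-1}$ is generated by the $m\times m$ minors of a Hankel matrix $(x_{i+j})$. The singularities of these varieties have received much attention [see Bertram (1992) for a resolution, Conca et al. (2018) and Ein et al. (2020) for their type, and Brogan (2024) and Chen et al. (2026) for their Hodge theory].

A finer invariant of an ideal $I$ is its Bernstein–Sato polynomial $b_I(s)$, introduced by Budur et al. (2006). The strong monodromy conjecture predicts that every pole of the topological zeta function of $I$ is a root of $b_I$. Closed formulas are available for few families [see Lőrincz et al. (2017) for generic maximal minors]. Recently Lin (2026) found the Bernstein–Sato polynomial of the square Hankel determinant, which is the case of genus zero and codimension one. Doan (2026) computed the topological zeta functions of all Hankel determinantal ideals and deduced the conjecture in that same square case. Budur and Doan (2026) identified these ideals as the local equations of hyperelliptic Brill–Noether loci.

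Here we treat all remaining codimensions, and curves of every genus. Fix $m\ge1$ and assume throughout that
$$\deg L\ge 4g+2m+1,\qquad\text{or}\qquad g=0\ \text{ and }\ \deg L\ge 2m-1. \tag{1.1}$$
Let $I$ be the ideal of $\sigma_{m-1}$, which has codimension $c=n-2m+2\ge2$. We prove that at every point $x$ of rank $r<m$
$$b_{I,x}(s)=\prod_{j=1}^{m-r}\prod_{d=0}^{j-1}\Big(s+2+\frac{c-2+d}{j}\Big). \tag{1.2}$$

Section 2 collects the facts and definitions we need. In Section 3 we compute Bernstein–Sato polynomials on certain varieties of Bézout identities. These are local models for the blow-up of $I$, which leads to (1.2) in Section 4. The strong monodromy conjecture is derived in Section 5. The two more technical proofs are given in the Appendix.

## 2 Secant varieties and Bernstein–Sato polynomials

Put $\gamma=c-2=n-2m$ and write $L=A\otimes B$ with $\deg A=\lfloor \deg L/2\rfloor$. A point $x\in X$ defines the bilinear form $H(x)(\varphi,\varphi')=x(\varphi\varphi')$ on $H^0(A)\times H^0(B)$. Its restriction to $H^0(A-G)\times H^0(B-G)$ is denoted by $H_G(x)$. For an effective divisor $G$ of degree $k\le m$ and $a=m-k$, the following hold.

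- **(F1)** $I$ is generated by the $m\times m$ minors of $H$.
- **(F2)** If $a\ge1$ and $\operatorname{rank}H_G(x)\le a$, then $x\in\langle 2G+G'\rangle$ for some effective $G'$ of degree $a$.
- **(F3)** $H_G(x)=0$ if and only if $x\in\langle 2G\rangle$.
- **(F4)** $G$ imposes independent conditions on $A$ and $B$, $2G$ does so on $L$, and $B-G$ is base point free.

Indeed, Theorem A of Agostini and Park (2025) shows that the ideal of $\sigma_r$ for a product $A'\otimes B'$ is generated by the minors of size $r+1$ if both factors have degree at least $2g+r$ and, for $g>0$, one has larger degree. Applied to $(A,B)$ and $(A-G,B-G)$, it gives (F1) and (F2). Multiplication of sections is surjective for degrees at least $2g$ and $2g+1$ [see Mumford (1970)], and for nonnegative degrees if $g=0$. This gives (F3), and (F1) for $m=1$. The only case outside these ranges is $g=\gamma=0$. There $\deg(L-2G)=2a-1$, so the spaces $\langle 2G+G'\rangle$ cover $X$, and the missing cases of (F2) and (F3) are trivial. Finally, (F4) follows from Riemann–Roch.

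We use right $D$-modules. Let $f_1,\dots,f_M$ be nonzero generators of an ideal $I\subset\mathcal O(X)$. Grade the Weyl algebra of $X\times\mathbb C^M$ by $\deg\zeta_i=1$ and $\deg\partial_{\zeta_i}=-1$, where $\zeta$ is the coordinate on $\mathbb C^M$. Let $V^j$ be the span of the components of degree at least $j$, and put $\theta=\sum\zeta_i\partial_{\zeta_i}$. Let $\delta$ be the image of $dx$ in the direct image of the canonical sheaf under the graph of $(f_1,\dots,f_M)$. Then $b_I$ is the monic generator of the ideal of polynomials $\psi$ with
$$\delta\,\psi(\theta)\in\delta\,V^1 .$$
Allowing denominators in $\mathcal O(X)$ that do not vanish at $x$ defines $b_{I,x}$. These polynomials depend only on $I$, and their roots are negative rational numbers [see Budur et al. (2006)].

We also need a version on singular spaces. Let $Y$ be an irreducible closed subvariety of an affine space with Weyl algebra $D$. Let $f$ be a polynomial such that $U=Y\setminus\{f=0\}$ is smooth and nonempty, and let $\omega$ be a nowhere vanishing top form on $U$. With $i$ the inclusion of $U$ and $\Omega_U$ its canonical sheaf, consider the $D[t]$-module
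$$\mathcal M=\Gamma(i_+\Omega_U)[t]f^t\ \ni\ e=\omega f^t\otimes1 .$$
It is the union of the submodules $ef^{-j}D[t]$. We write $b_Y(t)$ for the monic generator of the ideal of polynomials $\psi$ with
$$\psi(t)\,e\in ef\,D[t], \tag{2.1}$$
and $b_{Y,p}$ for its local version at $p\in Y$.

The usual properties hold. The set where (2.1) fails for a given $\psi$ is closed, and $b_Y$ is the least common multiple of the $b_{Y,p}$. By Kashiwara's equivalence and faithful flatness, $b_{Y,p}$ depends only on the analytic germ of $(Y,f,\omega)$. It does not change if $f$ and $\omega$ are multiplied by units, or if $Y$ is multiplied by a smooth factor with a volume form. Replacing $\omega$ by $f^2\omega$ replaces $t$ by $t+2$.

Finally, the Euler operator $\theta$ in any set of coordinates $\zeta$ satisfies
$$\theta(\theta-1)\cdots(\theta-N+1)=\sum_{|\mu|=N}\frac{N!}{\mu!}\,\zeta^\mu\partial_\zeta^\mu . \tag{2.2}$$

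## 3 Varieties of Bézout identities

For $k,\ell\ge0$ consider tuples $(u,y,v,\tau)$, where $u\in\mathbb C[z]$ is monic of degree $k$, the polynomials $y,v_1,\dots,v_\ell$ have degree less than $k$, and $\tau\in\mathbb C^\ell$. Let $\mathbf y$ be multiplication by $y$ on $\mathbb C[z]/(u)$, and let $R=\det\mathbf y$ be the resultant of $u$ and $y$. We define
$$Y_{k,\ell}=\text{closure of }\ \{R\ne0,\ \ v_iy\equiv\tau_i \bmod u\ \text{ for all } i\}.$$
On this irreducible variety
$$v_iy-uw_i=\tau_i$$
for polynomials $w_i$ whose coefficients are regular functions. For $k=0$ we have $u=R=1$, $y=v_i=0$, $w_i=-\tau_i$ and $Y_{0,\ell}=\mathbb C^\ell$. We put
$$f=\tau_1^aR,\qquad \omega=\tau_1^{\gamma-\ell}\,\frac{du\,dy\,d\tau}{R}, \tag{3.1}$$
where $du$ and $dy$ are the volume forms in the coefficients. The pair $(a,\ell)$ is called *admissible* if either $a\ge1$ and $\ell=1$, or $a=0$ and $\ell=\gamma$. Two symmetries will be used.

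- **(S1)** For a fixed polynomial $h$, the map $(y,v_i)\mapsto(hy,h^{-1}v_i) \bmod u$ is an automorphism of the open set where $u$ is coprime to $h$. It preserves $\omega$, $\gcd(u,y)$ and the ideals of minors of $\mathbf y$, and it multiplies $f$ by a unit. Taking for $h$ a power of $z-z_0$, any given $y\ne0$ can be moved to degree $k-1$.
- **(S2)** For $\ell=1$, exchanging $y$ and $v_1$ is an automorphism. It sends $R$ to $\tau_1^k/R$. It sends $\omega$ to $\pm\omega$, because $dy/R$ is the invariant form on the unit group of $\mathbb C[z]/(u)$.

The next lemma describes one step of the Euclidean algorithm. Primes refer to $Y_{k-1,\ell}$.

**Lemma 3.1.** *For $k\ge1$ the formulas*
$$u=(z-\alpha)u'-y',\qquad y=\beta u',\qquad v_i=(z-\alpha)v_i'-w_i',\qquad \tau_i=\beta\tau_i'$$
*identify $\mathbb C^2\times Y_{k-1,\ell}$ with a chart of the blow-up of $Y_{k,\ell}$ along the ideal of coefficients of $y$, namely the chart where the coefficient of $z^{k-1}$ generates this ideal. Moreover $\gcd(u',y')=\gcd(u,y)$ if $\beta\ne0$, and*
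$$R=\pm\beta^kR',\qquad f=\pm\beta^{a+k}f',\qquad \omega=\pm\beta^{\gamma-1}\,d\alpha\,d\beta\,\omega'. \tag{3.2}$$

***Proof:*** Substitution gives $v_iy-u\,\beta v_i'=\tau_i$. Since $u\equiv-y'\bmod u'$, we obtain $R=\pm\beta^kR'$ and the statement about the gcd. Hence the formulas define a map to the chart.

Conversely, $\beta$ and $u'=y/\beta$ are regular on the chart. Division of $u$ by $u'$ yields $\alpha$ and $y'$. Division of $v_iu'$ by $u$ yields the quotient $v_i'$ and the remainder $\tau_i'$. These regular maps are mutually inverse on dense open sets, and therefore everywhere. The formula for $\omega$ follows from $du\,dy=\pm\beta^{k-1}d\alpha\,d\beta\,du'\,dy'$ and $\tau=\beta\tau'$. ∎

We put
$$\Pi_{a,k}(t)=\prod_{j=a}^{a+k}\prod_{d=0}^{j-1}(jt+\gamma+d).$$

**Theorem 3.2 (Upper bound).** *If $(a,\ell)$ is admissible and $Y=Y_{k,\ell}$ is equipped with (3.1), then $b_Y$ divides $\Pi_{a,k}$.*

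***Proof:*** We begin with the resultant itself. Walters (2015) proved that the polynomial $\det(w,Mw,\dots,M^{k-1}w)$ on $\mathbb C^{k\times k}\times\mathbb C^k$ has Bernstein–Sato polynomial $\prod_{0\le d<j\le k}(s+1+d/j)$. On the open set where the first basis vector is cyclic for $M$, there is a unique change of basis that fixes this vector and turns $M$ into a companion matrix. So this open set is the product of $\mathbb C^{2k}$ with a smooth variety, and the determinant is $R$ times a unit. Consequently
$$b_R(s)\ \text{ divides }\ \prod_{0\le d<j\le k}\Big(s+1+\frac dj\Big). \tag{3.3}$$
This settles the case $a=\gamma=0$, where $e=R^{t-1}du\,dy$.

In the other cases we use induction on $k$. Let $\Pi'=\Pi_{a+1,k-1}$, with $\Pi'=1$ if $k=0$, and let $Z=\{v=0,\ \tau=0\}$.

*Step 1: $\Pi'$ satisfies (2.1) outside $Z$.* For $k=0$ the function $f$ is a unit there. For $k\ge1$, some $v_i$ is nonzero at a given point of $Y\setminus Z$, say $v_1$. Nearby we have $(v_i,\tau_i)=\kappa_i(v_1,\tau_1)$ with regular functions $\kappa_i$. Thus $Y$ is locally $Y_{k,1}\times\mathbb C^{\ell-1}$, and (3.1) becomes the same formula with $\ell=1$.

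Now apply (S1) and Lemma 3.1 with the roles of $y$ and $v_1$ exchanged, so that $\beta$ is a unit. By (S2) and (3.2),
$$\tau_1=\beta\tau_1',\qquad R=\pm\frac{(\beta\tau_1')^k}{\beta^k(\tau_1')^{k-1}/R'}=\pm\tau_1'R',\qquad \omega=\pm\beta^{\gamma-1}d\alpha\,d\beta\,\omega' .$$
Up to units and a smooth factor, this is $Y_{k-1,1}$ with $a+1$ in place of $a$. The induction hypothesis applies.

*Step 2: the Euler operator.* By Step 1, the class of $\Pi'(t)e$ modulo $efD[t]$ is killed by all monomials of some degree $N$ in the coordinates $(v,\tau)$. The Euler operator $\theta$ in these coordinates is tangent to $Y$, and $e\theta=-(at+\gamma)e$. By (2.2),
$$b_Y\ \text{ divides }\ \Pi'(t)\prod_{d=0}^{N-1}(at+\gamma+d).$$
If $a=0<\gamma$, the proof is complete. If $a\ge1$, it remains to show that no real $t_0$ with $a(t_0+1)+\gamma\le0$ is a root of $b_Y$.

*Step 3: removing the factors with $d\ge a$.* For such $t_0$ we have $t_0\le-1$, and every factor of $\Pi'$ is negative at $t_0-i$ for all $i\ge0$. Let $\mathcal Q$ be the localization of $\mathcal M/efD[t]$ at the ideal $(t-t_0)$ of $\mathbb C[t]$. It suffices to prove $\mathcal Q=0$.

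Step 1 with $t$ replaced by $t-i$ gives $\Pi'(t-i)\,ef^{-i}\in ef^{1-i}D[t]$ outside $Z$. Hence $\mathcal Q$ is supported on $Z$. By Kashiwara's lemma, $\mathcal Q$ vanishes if $\mathcal Q/\sum\mathcal Q\,\partial_v$ does, where $\partial_v$ runs over the derivatives in the coefficients of $v_1$.

The set $U$ is a graph over $\{\tau_1R\ne0\}\subset\mathbb C^{2k+1}$. Therefore
$$\mathcal M\Big/\sum\mathcal M\,\partial_v=\mathbb C[u,y,\tau_1,(\tau_1R)^{-1},t]\cdot ef,\qquad ef=\tau_1^{a(t+1)+\gamma-1}R^{t}\,du\,dy\,d\tau_1 ,$$
as a module over the differential operators in $(u,y,\tau_1)$. At $t_0$ the exponent of $\tau_1$ is negative, so differentiation produces all lower powers of $\tau_1$, with coefficients invertible at $t_0$. By (3.3), none of the numbers $t_0-1,t_0-2,\dots$ is a root of $b_R$, so the functional equation of $R$ produces all lower powers of $R$. After localization the module is thus generated by $ef$, and $\mathcal Q/\sum\mathcal Q\,\partial_v=0$. ∎

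**Theorem 3.3 (Lower bound).** *Let $a=0$, $k\ge1$ and $Y=Y_{k,\gamma}$. At the point $p=(z^k,0,0,0)$, the polynomial $b_{Y,p}$ is a constant multiple of $\Pi_{0,k}$.*

***Proof:*** Give weight $k-i$ to the coefficients of $z^i$ in $u,y,v$, and weight $2k$ to $\tau$. This $\mathbb C^*$-action contracts $Y$ to $p$ and rescales $f$ and $\omega$, so $b_{Y,p}=b_Y$. By Theorem 3.2 we only have to show that $\Pi_{0,k}$ divides $b_Y$.

Iterating Lemma 3.1 gives a polynomial map $\Psi:\mathbb C^{2k}\times\mathbb C^\gamma\to Y$. We denote the coordinates used in passing from degree $j-1$ to degree $j$ by $(\alpha_j,\beta_j)$, and those of $Y_{0,\gamma}$ by $\eta$. After adjusting signs,
$$\Psi^*(\omega f^t)=\prod_{j=1}^k\beta_j^{\,jt+\gamma-1}\ d\alpha\,d\beta\,d\eta .$$
The successive monic polynomials satisfy $u_j=(z-\alpha_j)u_{j-1}-\beta_{j-1}u_{j-2}$. Hence the sum of the squares of the roots of $u$ is $\sum\alpha_j^2+2\sum_{j<k}\beta_j$. Moreover, $\beta_k$ and $\eta_i$ are the coefficients of $z^{k-1}$ in $y$ and $v_i$. So there is a polynomial $q$ on the ambient space of $Y$ with
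$$\Psi^*q=\tfrac12\sum\alpha_j^2+\sum\beta_j+\tfrac12\sum\eta_i^2 .$$

For a polynomial $\varphi$ on the ambient space put
$$J(t,\varphi)=\int_{\mathbb R^k\times(0,\infty)^k\times\mathbb R^\gamma}\Psi^*\big(\varphi\exp(-q)\,\omega f^t\big),\qquad \Gamma_k(t)=\prod_{j=1}^k\Gamma(jt+\gamma).$$
The integral factorizes for each monomial of $\Psi^*\varphi$. Thus $J(t,\varphi)\in\Gamma_k(t)\,\mathbb C[t]$, and $J(t,1)$ is a nonzero constant multiple of $\Gamma_k(t)$.

Now let $b_Y(t)e=efP(t)$, and write $P(t)\exp(-q)=\varphi_t\exp(-q)$, where $\varphi_t$ is also polynomial in $t$. We pair this equation with $\exp(-q)$ and integrate. For large $\operatorname{Re}t$ integration by parts produces no boundary terms, so
$$b_Y(t)\,J(t,1)=J(t+1,\varphi_t)\in\Gamma_k(t+1)\,\mathbb C[t].$$
The assertion follows from $\Gamma_k(t+1)=\Pi_{0,k}(t)\Gamma_k(t)$. ∎

**Remark 3.4.** The varieties $Y_{k,1}$ are essentially the local models used by Schieder (2018) for the Vinberg degeneration of the moduli of $SL_2$-bundles. Under the weight in the last proof, the $\alpha_j$ and $\beta_j$ are independent normal and gamma variables, as in the tridiagonal model of Dumitriu and Edelman (2002). Lin (2026) detects roots for the square Hankel determinant by a related integration over the positive definite cone.

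## 4 The Bernstein–Sato polynomial of a secant variety

We first state a general result which allows us to work on the blow-up. Its proof is in Appendix A.1.

**Theorem 4.1.** *Let $I$ be any nonzero ideal on an affine space $X$, and let $\pi:\mathcal Y\to X$ be its blow-up. Equip $\mathcal Y$ with a local generator of $I\mathcal O_{\mathcal Y}$ and the form $\pi^*dx$. Then $b_{I,x}$ is the least common multiple of the polynomials $b_{\mathcal Y,p}$ with $\pi(p)=x$.*

We return to the ideal of $\sigma_{m-1}$. Let $G$ be an effective divisor, and let $\Delta$ be a union of small disjoint closed discs centered at points that include its support. Embed $\Delta$ in $\mathbb C$ by a holomorphic function $z$, and trivialize $A$ and $B$ on $\Delta$. Let $u_G$ be the monic polynomial with divisor $G$. For holomorphic functions $u,y$ on $\Delta$, where $u$ has no zero on $\partial\Delta$, define $\rho(u,y)\in X$ by
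$$\rho(u,y)(\varphi)=\frac1{2\pi i}\oint_{\partial\Delta}\varphi\,\frac yu\,dz .$$
For fixed $u$ these functionals fill $\langle\operatorname{div}u\rangle$.

Suppose $k=\deg G\le m$, put $a=m-k$, and choose a complement $W$ of $\langle2G\rangle$ in $X$. A *datum* is one of the following.

1. A divisor $G$ of degree $m$. We put $\ell=\gamma$, fix a basis $\xi_1,\dots,\xi_\gamma$ of $W$, and let $\Xi=\{\xi_0\}$ be a point.
2. A divisor $G$ of degree $k<m$, together with a line $\mathbb C\xi_0$ in $W\cong X/\langle2G\rangle$ such that $\operatorname{rank}H_G(\xi_0)>a$. We put $\ell=1$ and let $\xi_1$ vary in an affine hyperplane $\Xi\subset W\setminus\{0\}$ through $\xi_0$.

In both cases $(a,\ell)$ is admissible. Near the point $o=((u_G,0,0,0),\xi_0)$ of $Y_{k,\ell}\times\Xi$ we define a map to $X$ by
$$\Phi=\rho(u,y)+\sum_{i=1}^\ell\tau_i\xi_i .$$
We write $I_l(\cdot)$ for the ideal of minors of size $l$. The next theorem is proved in Appendix A.2.

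**Theorem 4.2 (Local structure of the blow-up).** *For every datum, the following hold near $o$.*

1. *$I_l(H)$ pulls back to $I_l(\mathbf y)$ for $l\le k$, and to $(\tau_1^{l-k}R)$ for $k\le l\le m$. In particular $I$ pulls back to $(f)$.*
2. *$\Phi^*dx$ is a unit times the product of $f^2\omega$ with a volume form of $\Xi$.*
3. *$\Phi$ lifts to an isomorphism of the analytic germ $(Y_{k,\ell}\times\Xi,o)$ onto the germ of $\mathcal Y$ at a point of $\pi^{-1}(0)$.*

*Every point of $\pi^{-1}(0)$ arises in this way.*

**Theorem 4.3.** *Assume (1.1). At every point $x$ of rank $r<m$, the polynomial $b_{I,x}$ is given by (1.2). In particular*
$$b_I(s)=\prod_{j=1}^{m}\prod_{d=0}^{j-1}\Big(s+2+\frac{c-2+d}{j}\Big). \tag{4.1}$$

***Proof:*** Up to a constant, the right-hand side of (1.2) is $\Pi_{0,m-r}(s+2)$.

Let $p\in\pi^{-1}(x)$. As $I$ is generated in one degree, $\mathcal Y$ lies in the product of $X$ with a projective space and is stable under scaling of the first factor. We may therefore assume that $p$ is so close to $\pi^{-1}(0)$ that it lies in a chart of Theorem 4.2. From $f(p)=0$ we get $\tau=0$, because $\tau_i\ne0$ forces $R\ne0$. Thus $x=\rho(u,y)$, and
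$$r\le k-\deg\gcd(u,y). \tag{4.2}$$
Hence (S1) and Lemma 3.1 can be applied $r$ times with $\beta\neq0$. Up to units and a smooth factor, they identify the germ at $p$ with a germ of $(Y_{k-r,\ell},f,f^2\omega)$, with the same $a$. By Theorem 3.2, $b_{\mathcal Y,p}(s)$ divides $\Pi_{a,k-r}(s+2)$, which divides $\Pi_{0,m-r}(s+2)$.

To see that this bound is attained, let $x\in\langle G_0\rangle$ with $\deg G_0=r$. Choose a point $p_0\in C$ outside $G_0$, and use the datum $G=G_0+(m-r)p_0$ with $z(p_0)=0$. Then $x=\rho(u_{G_0},y_0)$ with $\deg y_0<r$, and $y_0$ is coprime to $u_{G_0}$ because $r$ is minimal. After scaling $x$, the point $(u_G,z^{m-r}y_0,0,0)$ lies in the chart and maps to $x$. Its gcd is $z^{m-r}$, so the $r$ steps above lead to the point $(z^{m-r},0,0,0)$ of $Y_{m-r,\gamma}$. Theorem 3.3 gives equality there.

Now (1.2) follows from Theorem 4.1, and (4.1) follows by taking the least common multiple over $x$. ∎

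For the projective secant variety, the product in (4.1) stops at $j=m-1$. For $m=2$, that is, for the cone over the curve itself, we obtain
$$b_I(s)=(s+n-2)\Big(s+\frac n2\Big)\Big(s+\frac{n+1}2\Big).$$

**Corollary 4.4 (Hankel matrices).** *Let $m\le\min(p,q)$ and $c=p+q-2m+1\ge2$. The ideal of $m\times m$ minors of the generic $p\times q$ Hankel matrix has Bernstein–Sato polynomial (4.1).*

***Proof:*** This is the ideal of $\sigma_{m-1}$ for $C=\mathbb P^1$ and $\deg L=p+q-2\ge2m-1$. ∎

**Corollary 4.5 (Brill–Noether loci).** *Let $C'$ be a hyperelliptic curve of genus $g'\ge2$, let $0\le d'\le g'-1$, and assume $c=g'-d'+2r\ge2$. At a point $L'\in W^r_{d'}(C')$, the ideal of $W^r_{d'}(C')$ in $\operatorname{Pic}^{d'}(C')$ has local Bernstein–Sato polynomial (4.1) with $m=h^0(L')-r$.*

***Proof:*** By Theorem 1.1 of Budur and Doan (2026), this ideal is, étale locally at $L'$ and up to a smooth factor, the ideal of minors of size $h^0(L')-r$ of the generic $h^1(L')\times h^0(L')$ Hankel matrix at the origin. ∎

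**Remark 4.6.** The condition $c\ge2$ is necessary. The determinant $x_0x_2-x_1^2$ has Bernstein–Sato polynomial $(s+1)(s+3/2)$, whereas (4.1) would give an additional factor $s+2$. The only case excluded in the two corollaries is $c=1$, which is that of Lin (2026). For $g\ge1$ we do not claim that the degree bound in (1.1) is optimal.

## 5 The strong monodromy conjecture

Consider a log resolution of $I$ with divisors $E_i$. Let $N_i$ be the order of $I$ along $E_i$, and $\nu_i-1$ the order of the Jacobian. Let $E_J^\circ$ be the set of points lying on exactly the divisors indexed by $J$, and $F_x$ the fiber over $x$. The local topological zeta function [see Denef and Loeser (1992)] is
$$Z_{I,x}(s)=\sum_J\chi(E_J^\circ\cap F_x)\prod_{i\in J}\frac1{N_is+\nu_i}.$$

**Theorem 5.1.** *Assume (1.1). For every $x\in\sigma_{m-1}$, the product $b_{I,x}(s)Z_{I,x}(s)$ is a polynomial. The same holds for the ideals in Corollaries 4.4 and 4.5.*

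***Proof:*** We show that the blow-up of $I_1(H)\cdots I_m(H)$ is a log resolution, and we find its numerical data. It is an isomorphism outside $\sigma_{m-1}$ and factors through $\mathcal Y$. By scaling it suffices to work over the charts of Theorem 4.2, where it is the blow-up of $I_1(\mathbf y)\cdots I_k(\mathbf y)$.

The ideal $I_1(\mathbf y)$ is generated by the coefficients of $y$. By (S1) and Lemma 3.1, its blow-up is covered by open subsets of $\mathbb C^2\times Y_{k-1,\ell}$. There $\mathbf y/\beta$ and $\mathbf y'$ have the same cokernel, since $(u,u')=(u',y')$. Invariance of Fitting ideals gives $I_l(\mathbf y)=\beta^lI_{l-1}(\mathbf y')$.

After $k$ steps we reach the smooth space $\mathbb C^{2k}\times\mathbb C^\ell\times\Xi$. By (3.2), the generator of $I$ and the Jacobian are, up to units,
$$\eta_1^a\prod_{j=1}^k\beta_j^{a+j}\qquad\text{and}\qquad \eta_1^{2a+\gamma-\ell}\prod_{j=1}^k\beta_j^{2(a+j)+\gamma-1}.$$
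Over a point of rank $r$, the coordinates $\beta_k,\dots,\beta_{k-r+1}$ are nonzero by (4.2). So the divisors through any point of $F_x$ have data $(N,\nu)=(j,2j+\gamma)$, with distinct $j\in\{1,\dots,m-r\}$. The denominator of each nonzero term of $Z_{I,x}$ therefore divides $\prod_{j\le m-r}(js+2j+\gamma)$. Up to a constant, this is the product of the factors with $d=0$ in (1.2). ∎

For $g=0$ these numerical data agree with those found by Doan (2026). The same resolution shows that every candidate pole it gives for the motivic zeta function is a root of $b_{I,x}$.

## References

Agostini, D. and Park, J. (2025). Determinantal ideals of secant varieties. arXiv:2510.01895.

Bertram, A. (1992). Moduli of rank-2 vector bundles, theta divisors, and the geometry of curves in projective space. *J. Differential Geom.* 35, 429–469.

Brogan, D. (2024). Invariants of the singularities of secant varieties of curves. arXiv:2408.16736.

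Budur, N. and Doan, A.-K. (2026). Hyperelliptic Brill–Noether loci. arXiv:2608.21301.

Budur, N., Mustață, M. and Saito, M. (2006). Bernstein–Sato polynomials of arbitrary varieties. *Compos. Math.* 142, 779–797.

Chen, Q., Dirks, B., Olano, S. and Raychaudhury, D. (2026). Hodge theory of secant varieties. arXiv:2602.04038.

Conca, A., Mostafazadehfard, M., Singh, A. K. and Varbaro, M. (2018). Hankel determinantal rings have rational singularities. *Adv. Math.* 335, 111–129.

Denef, J. and Loeser, F. (1992). Caractéristiques d'Euler–Poincaré, fonctions zêta locales et modifications analytiques. *J. Amer. Math. Soc.* 5, 705–720.

Doan, A.-K. (2026). Local topological zeta functions of generic symmetric and catalecticant determinantal varieties. arXiv:2610.23689.

Dumitriu, I. and Edelman, A. (2002). Matrix models for beta ensembles. *J. Math. Phys.* 43, 5830–5847.

Ein, L., Niu, W. and Park, J. (2020). Singularities and syzygies of secant varieties of nonsingular projective curves. *Invent. Math.* 222, 615–665.

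Eisenbud, D. (1995). *Commutative Algebra with a View Toward Algebraic Geometry.* Springer.

Lin, X. (2026). The Bernstein–Sato polynomial of the Hankel determinant. arXiv:2609.19763.

Lőrincz, A. C., Raicu, C., Walther, U. and Weyman, J. (2017). Bernstein–Sato polynomials for maximal minors and sub-maximal Pfaffians. *Adv. Math.* 307, 224–252.

Malgrange, B. (1975). Le polynôme de Bernstein d'une singularité isolée. *Lecture Notes in Math.* 459, 98–119.

Mumford, D. (1970). Varieties defined by quadratic equations. In *Questions on Algebraic Varieties*, Cremonese, 29–100.

Schieder, S. (2018). Picard–Lefschetz oscillators for the Drinfeld–Lafforgue–Vinberg degeneration for $SL_2$. *Duke Math. J.* 167, 835–921.

Walters, R. (2015). The Bernstein–Sato $b$-function of the space of cyclic pairs. *Publ. Res. Inst. Math. Sci.* 51, 273–288.

## A Technical details

### A.1 Proof of Theorem 4.1

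We use the notation of Section 2 over a principal open subset $X^\circ$ of $X$. On the set $\zeta_i\ne0$ take the coordinates $x$, $\zeta_j/\zeta_i$ and $\zeta_i$, in which $\theta=\zeta_i\partial_{\zeta_i}$. The graph of $(f_1,\dots,f_M)$ becomes the graph of $f_i$ over the $i$-th chart of $\mathcal Y$, with the exceptional divisor removed.

Under the graph description of Malgrange (1975), $e$, $te$ and $ef$ correspond to $\delta$, $\delta\theta$ and $\delta\zeta_i$. So $\psi$ satisfies (2.1) on this chart if and only if $\delta\psi(\theta)=\delta P$, where $P$ is a sum of homogeneous operators of positive degree with poles along $\zeta_i=0$. Clearing denominators, this is equivalent to
$$\delta\,\psi(\theta)\,\zeta_i^N\in\delta\,V^{N+1}\quad\text{for some } N. \tag{A.1}$$

The Bernstein–Sato polynomial of $I$ on $X^\circ$ satisfies (A.1) for every $i$. Conversely, suppose that $\psi$ does. For large $N$ and all $|\mu|=N$ we then have $\delta\psi(\theta)\zeta^\mu\in\delta V^{N+1}$, and (2.2) gives
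$$\delta\,\psi(\theta)\,\theta(\theta-1)\cdots(\theta-N+1)\in\delta\,V^1 .$$
The Bernstein–Sato polynomial has only negative roots, so it divides $\psi$.

This proves the statement over $X^\circ$. The local statement follows by shrinking $X^\circ$ around $x$, since $\pi$ is proper and the set where (2.1) fails is closed. ∎

### A.2 Proof of Theorem 4.2

For each $G$ we fix one choice of $z$, of the trivializations and of $W$, and for each datum one choice of $\Xi$. We first prove parts 1 and 2. Lemma A.2 then shows that the lift of $\Phi$ is an embedding, and Lemma A.3 is used to show that it is onto.

**The minors.** By (F4), there are bases of $H^0(A)$ and $H^0(B)$, holomorphic in $u$, with two properties. Their first $k$ members restrict to dual bases of $\mathbb C[z]/(u)$ for the residue pairing, and the other members are divisible by $u$. In these bases $H(\rho(u,y))=\operatorname{diag}(\mathbf y,0)$.

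Denote the blocks of $H(\xi_i)$ by $\xi_i^{11},\xi_i^{12},\xi_i^{21},\xi_i^{22}$, and multiplication by $v_i$ by $\mathbf v_i$. Since $\mathbf y\mathbf v_i=\mathbf v_i\mathbf y=\tau_i$, the upper left block of $H(\Phi)$ is
$$P=\mathbf yK,\qquad K=1+\sum\mathbf v_i\xi_i^{11}.$$
The matrix $K$ is invertible near $o$, and $Q_i=K^{-1}\mathbf v_i$ satisfies $PQ_i=Q_iP=\tau_i$. The off-diagonal blocks are $P\sum Q_i\xi_i^{12}$ and $\sum\xi_i^{21}Q_iP$. Hence holomorphic changes of bases, trivial where $v=0$, transform $H(\Phi)$ into
$$\operatorname{diag}\Big(P,\ \sum\tau_iS_i\Big),\qquad S_i=\xi_i^{22}-\xi_i^{21}\sum_jQ_j\xi_j^{12}. \tag{A.2}$$

By Jacobi's formula, a minor of $P$ of size $k-j$ is $\pm\det P$ times a minor of $P^{-1}$ of size $j$. Using $\tau_iP^{-1}=Q_i$, we obtain
$$\Lambda^mH(\Phi)=\tau_1^a\det P\cdot T,\qquad T=T_0+T_1+\cdots .$$
Here $T_j$ collects the minors that use $k-j$ of the first $k$ rows and columns. It is a homogeneous polynomial of degree $j$ in the $Q_i$. Up to signs and indexing,
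$$T_0=\Lambda^aS_1\quad(T_0=1\text{ if }a=0),\qquad T_1=\sum_iQ_i\otimes\Lambda^{a+1}S_i. \tag{A.3}$$
At $o$ we have $S_i=H_G(\xi_i)$, so $T(o)\ne0$ and $I$ pulls back to $(f)$. The same calculation applies to minors of size $l$ with $k\le l\le m$.

For $l\le k$, note that $\tau_i$ annihilates $\operatorname{coker}P$. Hence $\tau_iI_{l-1}(P)\subset I_l(P)$ [see Eisenbud (1995), Proposition 20.7]. By (A.2), $I_l(H)$ pulls back to $I_l(P)=I_l(\mathbf y)$. This proves part 1, and $\Phi$ lifts to the map $\tilde\Phi=(\Phi,[T])$ into $\mathcal Y$.

**The Jacobian.** The derivatives of $\Phi$ along $\tau$ and $\Xi$ lie in $W$. Up to a constant, their determinant is $1$ if $a=0$, and $\tau_1^{n-2k-1}=\tau_1^{2a+\gamma-1}$ otherwise. The derivative along $(\dot u,\dot y)$ is $\rho(u^2,u\dot y-y\dot u)$. The Sylvester map $(\dot u,\dot y)\mapsto u\dot y-y\dot u$ has determinant $\pm R$, and $\rho(u^2,\cdot)$ induces an isomorphism $\mathbb C[z]/(u^2)\to X/W$ for $u$ near $u_G$. This proves part 2.

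**Lemma A.1.** *Let $S$ be a bilinear form of rank greater than $a\ge1$, viewed as a tensor.*

1. *No nonzero linear form $\mu$ satisfies $\mu\wedge\Lambda^aS=0$ in the second tensor factor.*
2. *If $\Lambda^aS'$ is a unit multiple of $\Lambda^aS$, then $S'$ is a multiple of $S$. This also holds for a first order deformation $S'$ of $S$.*

***Proof:*** Part 1 is clear in bases in which $S$ is diagonal. For part 2, let $\Lambda^aS'=\kappa\Lambda^aS$. Restrict both forms to a pair of subspaces of dimension $a+1$ on which $S$ is nondegenerate. Their adjugates are proportional, so $S'=\kappa'S$ there, with $(\kappa')^a=\kappa$. Such pairs form a connected dense set, and there are only finitely many possible $\kappa'$. Hence $\kappa'$ is constant. ∎

**Lemma A.2.** *The point $\tilde\Phi(o)$ determines the datum, and $\tilde\Phi$ is a closed embedding of germs.*

***Proof:*** By (A.3) and Lemma A.1,
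$$\{\mu\in H^0(B)^*:\ \mu\wedge T(o)=0\}=H^0(B-G)^\perp. \tag{A.4}$$
This determines $G$ by (F4). If $a\ge1$, Lemma A.1 and (F3) then determine the line $\mathbb C\xi_0$.

Now take a Zariski tangent vector at $o$ that is killed by $d\tilde\Phi$, and denote derivatives along it by dots. Then $\dot\Phi=0$, and $\dot T$ is a multiple of $T(o)$. We show that the vector is zero.

Let $F_A\subset\Lambda^mH^0(A)^*$ consist of the exterior multiples of $\Lambda^kH^0(A-G)^\perp$, and define $F_B$ likewise. Then $T(o)\in F_A\otimes F_B$. By the product rule, the derivative of $T_0$, including that of the moving bases, lies in
$$F_A\otimes\Lambda^mH^0(B)^*+\Lambda^mH^0(A)^*\otimes F_B .$$
Reducing $\dot T$ modulo this space gives $\sum\dot{\mathbf v}_i\otimes\Lambda^{a+1}H_G(\xi_i)=0$. The second factors are linearly independent, by (F3) if $a=0$ and by the rank condition otherwise. Hence $\dot v=0$.

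Consequently $T=T_0$ to first order, in the original bases. Thus $\mu\wedge T=0$ to first order for every $\mu$ in the moving space $H^0(B-\operatorname{div}u)^\perp$. Differentiating and using (A.4), we see that this space is constant to first order. By (F4), some section in $H^0(B-G)$ is $u_G$ times a function that is invertible along $G$. It must be divisible by $u_G+\varepsilon\dot u$ modulo $\varepsilon^2$, which forces $\dot u=0$.

If $a\ge1$, Lemma A.1 now shows that $H_G(\dot\xi_1)$ is a multiple of $H_G(\xi_0)$. By (F3), $\dot\xi_1\in\mathbb C\xi_0$. Since $\dot\xi_1$ is tangent to $\Xi$, it vanishes. Finally, $0=\dot\Phi=\rho(u_G,\dot y)+\sum\dot\tau_i\xi_i$ gives $\dot y=0$ and $\dot\tau=0$. ∎

**Lemma A.3 (Lifting of arcs).** *Let $x(\lambda)$ be a holomorphic arc in $X$ with $x(0)=0$ and $x(\lambda)\notin\sigma_{m-1}$ for $\lambda\ne0$. For some datum, $x$ is the image under $\Phi$ of an arc through $o$.*

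***Proof:*** Put $\mathcal O=\mathbb C\{\lambda\}$. We call $x$ *adapted to* $G$ if there are functions $u,y$, holomorphic near $\Delta\times\{0\}$, and $0\ne\tau\in\mathcal O$ such that
$$\operatorname{div}u|_{\lambda=0}=G,\qquad \tau\in(u,y),\qquad x-\rho(u,y)\in\lambda\tau\,X\otimes\mathcal O .$$
This does not depend on $z$ or the trivializations. The discs may be shrunk, and new ones may be added by setting $u=1$ and $y=0$ on them. The arc is adapted to $G=0$. Choose $G$ of maximal degree $k\le m$ to which it is adapted. By Weierstrass preparation and division, we may take $u\in\mathcal O[z]$ monic of degree $k$, and $\tau=vy-uw$ with polynomials $y,v$ of degree less than $k$.

*Normalization.* For a polynomial $h$ of degree less than $2k$ put $\tilde u=u+vh$ and $\tilde y=y+wh$. Then $\tau=v\tilde y-\tilde uw$, and
$$x-\rho(\tilde u,\tilde y)=\tau\Big[\frac{x-\rho(u,y)}{\tau}+\rho(u\tilde u,h)\Big].$$
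The bracket vanishes at $(\lambda,h)=(0,0)$. Its derivative in $h$ there is $\rho(u_G^2,\cdot)$, which is an isomorphism modulo $W$. By the implicit function theorem, there is $h(\lambda)$ with $h(0)=0$ for which the bracket lies in $W$. After another Weierstrass preparation we may thus assume
$$x=\rho(u,y)+\eta,\qquad \eta\in\lambda\tau\,W\otimes\mathcal O .$$
Since $x(0)=0$, we have $y|_{\lambda=0}=0$.

**Case 1: $k=m$.** Write $\eta=\sum\tau_i\xi_i$ and put $v_i=(\tau_i/\tau)v$. The $\tau_i$ and $v_i$ vanish at $\lambda=0$, and $R\ne0$ for $\lambda\ne0$. This is the required arc.

**Case 2: $k<m$.** Then $\eta\ne0$, because $x$ is not contained in $\sigma_{m-1}$. Write $\eta=\tau_1\xi$ with $\xi(0)\ne0$, and put $(v_1,w_1)=(\tau_1/\tau)(v,w)$. These polynomials vanish at $\lambda=0$. If $\operatorname{rank}H_G(\xi(0))>a$, then $(G,\mathbb C\xi(0))$ is a datum. Multiplying $\tau_1$ by a unit, we arrange $\xi\in\Xi$ and obtain the required arc.

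Suppose instead that the rank is at most $a$. By (F2), $\xi(0)\in\langle2G+G'\rangle$ with $\deg G'\le a$. Take $G'$ minimal. It is nonzero, since $\xi(0)\in W\setminus\{0\}$. Shrink $\Delta$ and add discs around the new points of $G'$, on which we set $u=1$, $y=v_1=0$ and $w_1=-\tau_1$. Then
$$\xi(0)=\rho\big(u^2|_{\lambda=0}\cdot u',\,y'\big),$$
where $u',y'$ are holomorphic on $\Delta$ and $\operatorname{div}u'=G'$. By minimality, $u'$ and $y'$ have no common zero. The functions
$$\tilde u=uu'-v_1y',\qquad \tilde y=yu'-w_1y'$$
satisfy $u\tilde y-y\tilde u=\tau_1y'$ and $v_1\tilde y-w_1\tilde u=\tau_1u'$. Therefore $\tau_1\in(\tilde u,\tilde y)$, and
$$x-\rho(\tilde u,\tilde y)=\tau_1\big[\xi-\rho(u\tilde u,y')\big]\in\lambda\tau_1\,X\otimes\mathcal O .$$
So $x$ is adapted to $G+G'$, which contradicts the maximality of $k$. ∎

**End of the proof of Theorem 4.2.** Let $p\in\pi^{-1}(0)$, and consider the arcs in $\mathcal Y$ through $p$ that are not contained in the exceptional divisor. Such arcs exist, and each is determined by its projection to $X$. By Lemma A.3, each is the image under $\tilde\Phi$ of an arc through $o$, for some datum. Then $\tilde\Phi(o)=p$, so by Lemma A.2 the datum is the same for all of them.

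The image of $\tilde\Phi$ is therefore a closed analytic subgerm of $(\mathcal Y,p)$ that contains all these arcs. By curve selection it is the whole germ. Since $\mathcal Y$ is reduced, the closed embedding $\tilde\Phi$ is an isomorphism. Taking $p=\tilde\Phi(o)$ for a given datum shows that this holds for every datum. ∎
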